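\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\title{Regression on a Graph in Almost-Linear Time,\\ with Arbitrary Real Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\vol}{\mathop{\mathrm{vol}}}

\begin{document}

\maketitle

\begin{abstract}
Total-variation penalization estimates a signal on a graph by balancing a weighted sum of squares at the vertices against a sum of absolute differences along the edges.
This article gives a deterministic algorithm that finds the exact estimate in $m^{1+o(1)}$ arithmetic operations, where $m$ counts the vertices and edges.
The bound holds for every graph and for all real data, weights and smoothing parameters.
In particular it does not depend on how many orders of magnitude the weights span.
The best published bound of this kind, for $n$ vertices, is of order $nm$ up to a logarithm.

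For planar graphs with weights of comparable size, which include images, a simpler algorithm needs $O(n\log^5 n)$ operations.
Further examples are isotonic regression and parametric minimum cuts.
\end{abstract}

\section{Introduction}
Many regression problems come with a graph. The observations sit at the vertices, and an edge says that two of them are expected to be alike. Given responses $y_i$ on a graph $(\mathcal V,\mathcal E)$, we estimate the signal by a minimizer of
\[
Q(f)=\frac12\sum_{i\in\mathcal V}w_i(f_i-y_i)^2+\sum_{(i,j)\in\mathcal E}\lambda_{i,j}|f_j-f_i|,
\]
with weights $w_i\ge0$ and smoothing parameters $\lambda_{i,j}>0$. We write $n=|\mathcal V|$ and $m=|\mathcal V|+|\mathcal E|$.

Kovac and Smith (2009) describe an active set algorithm for this problem. Their Theorem~2 says that it finds a minimizer in finite time, whatever the input, and for an image they derive the bound $O(n^{5/2})$. In this article we keep the full generality of their theorem and, with a different algorithm, replace `finite' by $m^{1+o(1)}$. The exponent cannot be lowered, since the input must be read.

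By an operation we mean an addition, subtraction, multiplication, division or comparison of real numbers, or an ordinary instruction on a word of $O(\log m)$ bits. We round a real number only when it is bounded by a power of $m$, so that rounding can be done by bisection. An algorithm is \emph{strongly polynomial} if its operation count is polynomial in $m$ alone and, on rational input, its numbers have polynomial length.

\subsection{Motivating examples}
The numbers in $Q(f)$ need not be of one size. In disease mapping a weight reflects the population of a district. Local squeezing (Davies and Kovac 2001) shrinks some smoothing parameters geometrically and leaves the others alone. The baseline model of Kovac and Smith has a vertex of weight zero.

Unequal weights are a particular obstacle. A natural strategy is to find the median of the fitted values and to solve the two halves separately. However, most vertices may be so light that their positions cannot be seen until the heavy vertices have been fitted to very high accuracy, and this may happen at $n$ different scales. Our algorithm does not pay separately for each scale.

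In image analysis the graph is a grid and the weights are usually equal. For that case we obtain a sharper bound by more elementary means.

\subsection{Review of existing methods}
The problem can be solved in $O(n)$ operations on a path and $O(n\log n)$ on a tree (Davies and Kovac 2001; Kolmogorov, Pock and Rol\'inek 2016). On a general graph the level sets of the estimate are minimum cuts (Hochbaum 2001; Chambolle and Darbon 2009). The parametric flow algorithm of Gallo, Grigoriadis and Tarjan (1989) finds all of them in $O(nm\log(2+n^2/m))$ operations, which is $O(n^2\log n)$ for an image. We know of no better strongly polynomial bound in the literature. Even for one minimum cut with real capacities the published general bound is $O(nm)$ (Orlin 2013). Dadush et al.\ (2025) improve on this for structured networks, and Borradaile et al.\ (2011) achieve $O(n\log^3n)$ for planar networks with many sources and sinks.

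Flow problems with integer data can be solved in almost-linear time (Chen et al.\ 2022; van den Brand et al.\ 2023). Combined with bisection, these methods minimize $Q(f)$, but their operation count grows with the number of digits in the input.

We borrow several ideas. Contracting an arc that carries a large flow goes back to Tardos (1985) and Orlin (1993), and locating an unknown threshold by tests goes back to Megiddo (1983). We use the dynamic data structures of Chen et al.\ (2024), which build on Kyng, Meierhans and Probst Gutenberg (2024), and our resting flow is modelled on their method for strongly connected components. Our rule for rebuilding a routing follows the rebuilding game of Chen et al.\ (2022). The anchors resemble the sinks of local flow algorithms (Orecchia and Zhu 2014). To these we add a way of charging exploratory work to progress made later at a different threshold, and a recursive selection of thresholds that is indifferent to the weights.

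\section{Optimization Algorithm}
In Subsection~\ref{sec:conditions} we describe the minimizers through their level sets. In Subsection~\ref{sec:algorithm} we state the main theorem and give the algorithm.

\subsection{Conditions for minimization}
\label{sec:conditions}
An \emph{ordered problem} consists of a directed graph on a node set $N$, real numbers $a_v$ and $w_v\ge0$, and a window $[L,R]$. It asks us to minimize
\begin{equation}
\label{eq:ordered}
\sum_{v\in N}\left(\tfrac12w_vf_v^2-a_vf_v\right)
\end{equation}
subject to $L\le f_v\le R$ at every node and $f_u\le f_v$ on every arc $(u,v)$.

Since $|f_j-f_i|=2\max(f_i,f_j)-f_i-f_j$, minimizing $Q(f)$ is such a problem. We keep each vertex $i$, with $a_i$ equal to $w_iy_i$ plus the smoothing parameters of its edges. For each edge $(i,j)$ we add a node with $w=0$ and $a=-2\lambda_{i,j}$, which receives an arc from $i$ and an arc from $j$. The window is $[\min y_i,\max y_i]$.

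The \emph{volume} of a node is one plus its degree. From now on $m$ denotes $\vol(N)$, and we assume $L<R$. A set $S$ is \emph{upper} if no arc leaves it. Put
\[
b_t(S)=\sum_{v\in S}(a_v-tw_v),\qquad
\delta_t(S)=\max_{S'\ \mathrm{upper}}b_t(S')-b_t(S).
\]
We call $\delta_t(S)$ the \emph{deficit} of the upper set $S$, and call $S$ \emph{optimal} at $t$ if its deficit is zero.

\begin{lemma}
\label{lem:level}
A feasible $f$ minimizes (\ref{eq:ordered}) if and only if $\{f>t\}$ is optimal at every $t\in[L,R)$. In that case, for every upper set $S$ and every $t\in[L,R]$,
\begin{equation}
\label{eq:sharp}
\sum_{v\in S}w_v(t-f_v)_++\sum_{v\notin S}w_v(f_v-t)_+\le\delta_t(S).
\end{equation}
\end{lemma}

The algorithm groups the nodes into \emph{regions}, starting from single nodes. It maintains the property that every set that is optimal at any real $t$ is a union of regions. Hence every minimizer is constant on each region. An upper set that is a union of the current regions is called \emph{closed}.

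A \emph{division} at $t$ is a partition $(U,H,D)$ of $N$ such that $U$ and $U\cup H$ are closed and
\begin{equation}
\label{eq:division}
b_t(U\setminus S)\ge0\ge b_t(D\cap S)\quad\mbox{for all closed }S.
\end{equation}
We think of $U$ as lying above $t$, of $D$ as lying below, and of $H$ as undecided. The \emph{imbalance} of the division is the maximum of $|b_t(v)|$ over the regions $v$ of $H$. Its \emph{total imbalance} $r$ is the sum of these numbers. Both are zero if $H$ is empty. We also put
\[
\beta^+=\max_{S\ \mathrm{closed}}b_t(S\cap H),\qquad \beta^-=\beta^+-b_t(H).
\]
A set $Y\subseteq H$ has \emph{margin} $\omega>0$ if $U\cup Y$ is closed and $b_t(Y\setminus S)\ge\omega$ for every closed $S$ that does not contain $Y$.

\begin{lemma}
\label{lem:division}
Let $(U,H,D)$ be a division at $t$, and let $S$ be closed.
\begin{enumerate}
\item[(a)] We have $\delta_t(U\cup(S\cap H))=\beta^+-b_t(S\cap H)\le\min(\delta_t(S),r)$. Also $\delta_t(U)=\beta^+$, $\delta_t(U\cup H)=\beta^-$ and $\beta^++\beta^-\le r$.
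\item[(b)] If $t'\ge t$ then $\delta_{t'}(S\cap U)\le\delta_{t'}(S)+r$. If $t'\le t$ then $\delta_{t'}(S\cup U\cup H)\le\delta_{t'}(S)+r$.
\item[(c)] For every $t'$ we have $b_t(S\cap H)\ge\min(0,b_t(H))-\delta_{t'}(S)$.
\item[(d)] If $Y$ has margin $\omega$ and $\delta_t(S)<\omega$, then $Y\subseteq S$. Moving $Y$ into $U$ gives a division, lowers $\beta^+$ by $b_t(Y)$ and leaves $\beta^-$ unchanged.
\end{enumerate}
\end{lemma}
Proofs of all the lemmas are in the Appendix.

Reversing the arcs and changing the signs of $a$, $t$ and $f$ exchanges the roles of $U$ and $D$. We often describe only one of two such symmetric cases.

\subsection{Algorithm}
\label{sec:algorithm}
\begin{theorem}
\label{thm:main}
There is a deterministic, strongly polynomial algorithm that solves every ordered problem exactly in $m^{1+o(1)}$ operations. In particular, $Q(f)$ can be minimized within this bound on every graph, for all real data, all weights $w_i\ge0$ and all smoothing parameters $\lambda_{i,j}>0$.
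\end{theorem}

We fix an integer $p\ge4$ and describe an algorithm that needs $O(m^{1+3/p})$ operations. Constants may depend on $p$. Problems below a fixed size are solved by enumerating the upper sets, so we may assume that $m$ is large. Let
\[
k=3^p,\qquad K=400(1+\lceil\log_2m\rceil),
\]
and let $P$ be the least power of two that is at least $m^{10}$.

The aim is a division of imbalance zero in which neither $U$ nor $D$ holds nearly all of the volume. We describe the steps from the innermost outwards.

\subsubsection{Trying a threshold}
A \emph{trial} starts from a division $(U_0,H_0,D_0)$ at $t$, and has an \emph{allowance} $c$ and a \emph{target} $\Delta$. It merges regions, and it moves sets out of $H_0$, of volume less than $c$ in all on each side. It \emph{succeeds} as soon as the imbalance is at most $\Delta$. Otherwise it ends with a verdict on $t$, which we now define.

Consider the division $(\emptyset,N,\emptyset)$ at $L$ and all the divisions with which trials have ended. The first one of least imbalance is the \emph{record}, and $\rho$ denotes its imbalance. If $\rho$ ever becomes zero we abandon all work in progress and divide the problem as in Subsection~\ref{sec:dividing}. We say that $t$ is \emph{$c$-low} for $H_0$ if
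\[
\vol(H_0\cap S)\ge c\quad\mbox{for every closed $S$ with }\delta_t(S)<\rho/P^2.
\]
It is \emph{$c$-high} if the same holds with $H_0\setminus S$ in place of $H_0\cap S$. It is \emph{firmly} low or high if $\rho/P^2$ can be replaced by $\rho/P$. Such statements remain true as $\rho$ falls and regions merge. A \emph{verdict} says that $t$ is firmly $c$-low for $H_0$, or that it is firmly $c$-high.

A trial proceeds in \emph{stages}. Let $M$ be the imbalance at the start of a stage. For the budgets $W=1,2,4,\ldots$ in turn, the stage makes the probe described next. If the probe splits off a set we repeat it, up to $K$ times for each budget. If it merges regions the stage is over.

\subsubsection{Probing}
The \emph{network} of $H$ has the regions of $H$ and a root as its vertices. Its edges are the arcs between different regions, together with $\vol(v)$ parallel \emph{anchors} from each region $v$ to the root. A flow $x$ is positive on arcs and has either sign on anchors. It \emph{carries} $q$ if the net outflow from each region $v$ is $q_v$. Its potential is $\Phi(x)=\sum_eh_e(x_e)$, where $h_e(x)=-\log x$ on an arc, and on an anchor
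\[
h_e(x)=x^2/(2K)\ \mbox{ if }|x|\le K,\qquad h_e(x)=|x|-K/2\ \mbox{ otherwise}.
\]
The length $\ell_e$ is $1/x_e$ on an arc and $1$ on an anchor. The flow is \emph{$\epsilon$-centred} if there are prices $z$, zero at the root, such that
\begin{equation}
\label{eq:centred}
|h_e'(x_e)-(z_u-z_v)|\le\epsilon\ell_e\quad\mbox{for every edge }e=(u,v).
\end{equation}
The Appendix fixes two tolerances $\epsilon_0<\epsilon$, both of the form $m^{-o(1)}$. It shows how to alter a flow in short steps while keeping a close approximation $\tilde x$, the \emph{stored} flow.

Between probes we keep a \emph{resting flow}, which carries $0$ and is made $\epsilon_0$-centred after every change to $H$ or its regions. A probe starts from this flow and restores it afterwards. Write $b=b_t$, and let $q^s$ be the vector $sb$ with each entry rounded towards zero. The probe takes $s=1/(2M),1/M,2/M,\ldots,P/M$ in turn. At each value it holds an $\epsilon$-centred flow that carries $q^s$, and it knows the overflows
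\[
\Omega^\pm=\sum_{\mathrm{anchors}\ e}(\pm\tilde x_e-2K)_+.
\]
It then follows the first of these four cases that applies.

\begin{description}
\item[Splitting off a set.] Suppose $\Omega^+>W$; the case $\Omega^->W$ is symmetric. Let $X$ consist of the regions that have an anchor with $\tilde x_e\ge0.6K$, and all regions of $H$ reachable from them by arcs. Find an upper subset $Y$ of $X$ that maximizes the sum of $\lfloor sb(v)\rfloor-1$ over its regions. End the probe and move $Y$ into $U$. If this move would exhaust the allowance, give the verdict `low' instead.
\item[Reaching a verdict.] Suppose $s|b(H)|\ge3W$. End the probe. If $W\ge3Kc$, give the verdict `low' when $b(H)>0$ and `high' when $b(H)<0$.
\item[Merging of regions.] Suppose $s=P/M$. End the probe, and contract every arc on which it had reached $\tilde x_e>3m^3$.
\item[Raising the supplies.] Add $d=q^{2s}-q^s$ to the vector carried, by the procedure of Lemma~\ref{lem:transport}. The probe \emph{gives up} if $d$ has more than $16W$ nonzero entries, if that procedure gives up, or if the steps of the probe exceed $W/\epsilon^4$ in total length.
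\end{description}

\begin{lemma}
\label{lem:probe}
Let $W\le m^2$. A set $Y$ found by a probe has margin $M/P$ and satisfies $s|b(Y)|>W$. Merging keeps every optimal set a union of regions, and leaves $r\le m^5M/P$. Every verdict is true.
\end{lemma}

\subsubsection{Searching a window}
A \emph{search} is given an allowance $c$ and a partition $(U',H',D')$ that is a division at every point of a window $[L',R']$. Let $(U,H,D)$ be the record, with imbalance $\rho_0$, and let $\bar t$ be the point of the window nearest to its threshold.

We first estimate the solution on $H'$. By recursion we solve the ordered problem on the nodes of $U\setminus U'$ with window $[\bar t,R']$, and on those of $D\setminus D'$ with window $[L',\bar t]$. We call the resulting values $g_v$, and put $g_v=\bar t$ on $H$.

We then narrow a bracket, initially $[L',R']$, by trials. Each starts from $(U',H',D')$ with allowance $c$ and target $\rho_0/P^3$. The verdict `low' raises the left end and the verdict `high' lowers the right end. First we make a binary search among the points
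\begin{equation}
\label{eq:candidates}
g_v\pm3m\rho_0/w_v,\qquad v\in H',\ w_v>0,
\end{equation}
until none lies strictly inside the bracket. Then we bisect $5\log_2P$ times. If a trial succeeds, the search stops and is \emph{successful}. Otherwise it returns the left end of the final bracket if the right end has moved, and the right end if it has not.

\subsubsection{Selecting a threshold}
A \emph{selection} is given an allowance $c$ and a division $(U_0,H_0,D_0)$ on a window $[L_0,R_0]$.

If $c\le1$ it chooses $\tau$ in the window such that $b_\tau(H_0)\ge0$ unless $\tau=L_0$, and $b_\tau(H_0)\le0$ unless $\tau=R_0$. It makes one trial at $\tau$ with target $0$, and returns $\tau$.

If $c>1$ it takes working copies $(U',H',D')$ and $[L',R']$ of its arguments and repeats the following steps.
\begin{enumerate}
\item Search the working window with allowance $c$. If the search returns a point, return that point.
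\item Let $(U,H,D)$ be the new record. Among the upper subsets of $U\setminus U'$ that are unions of regions, find one, $Y$, that maximizes the sum of $b_{R'}(v)-\rho$ over its regions. By Lemma~\ref{lem:level} one recursive solution provides it. Move $Y$ into $U'$, and enlarge $D'$ symmetrically at $L'$. If $\vol(U'\setminus U_0)\ge c$ return $R'$. If $\vol(D'\setminus D_0)\ge c$ return $L'$.
\item Obtain $\tau$ from a selection on the working division and window, with allowance $c/k$.
\item Make a trial at $\tau$ from the working division, with allowance $c$ and target $0$. Set $L'=\tau$ if the verdict is `low' and $R'=\tau$ if it is `high'. If now $L'=R'$, return this point.
\end{enumerate}

\begin{lemma}
\label{lem:select}
A selection makes at most $2k+1$ passes. The point that it returns is $c$-low for $H_0$ unless it equals $L_0$, and is $c$-high for $H_0$ unless it equals $R_0$. The ordered problems solved in its steps 1 and 2 have volume $O(c)$. Each of its trials starts by putting volume $O(c)$ back into the network.
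\end{lemma}

\subsubsection{Dividing the problem}
\label{sec:dividing}
We make a selection on $(\emptyset,N,\emptyset)$ and $[L,R]$ with allowance $\gamma m$, where $\gamma>0$ is a small constant. At the point returned we make a final trial from $(\emptyset,N,\emptyset)$, with unlimited allowance and target $0$.

At this time or earlier we obtain a division $(U,H,D)$ at some $t$ with imbalance zero. We put $f=t$ on $H$, and solve recursively on $U$ with window $[t,R]$ and on $D$ with window $[L,t]$. By Lemmas~\ref{lem:level} and \ref{lem:division}(b) the result is a minimizer.

A window that is a single point needs no work. Otherwise the part concerned has volume at most $(1-\gamma)m$. After the final trial this follows from Lemma~\ref{lem:select}, since $U$ and $U\cup H$ are optimal. If the selection was interrupted, then both parts have volume $O(\gamma m)$.

\section{Computational Complexity}
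\label{sec:complexity}
The flow built by a probe is thrown away, so we must find something else to pay for it. We define \emph{activity} as the number of steps made by the resting flow, plus the number of edges inserted into or deleted from its network. The next lemma says that an expensive probe is always followed by comparable activity, even if the algorithm moves to a quite different threshold.

\begin{lemma}
\label{lem:later}
There is a constant $C_0$ such that a stage at $t$ does not go beyond the budget $W$ in either of the following cases.
\begin{enumerate}
\item[(a)] $W\ge C_0Km$.
\item[(b)] At the end of the stage or later, the resting flow is centred for a division at some $t_1$ with total imbalance $r_1\le M/P$. The activity $\mu$ from the start of the stage until then satisfies $W\ge C_0K(\mu+1)$. Finally, $t_1=t$ or $W\ge3Kc$.
\end{enumerate}
\end{lemma}

By (a) every stage ends, with $W\le m^2$. A stage that does not end its trial lowers the imbalance, so it merges or removes a region. Hence every trial ends.

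We now count the work outside the recursive solutions. At depth $j$ there are at most $(3k)^j$ selections, each with allowance $\gamma m/k^j$ and $O(\log m)$ trials. The depth is at most $1+\log_km$. So the allowances of all trials but the final one add up to $m^{1+1/p+o(1)}$. The same bound holds for the volume ever inserted into the network, and Subsection~\ref{app:flow} shows that it therefore holds for the total activity.

Consider a stage that is not one of the last two in its trial. By Lemma~\ref{lem:probe} the next stage ends with $r\le m^{10}M/P^2\le M/P$. So Lemma~\ref{lem:later}(b) applies with $t_1=t$, and each unit of activity is counted at most twice in this way.

For the last two stages we use the first successful search that begins after the trial. It ends with $r\le mM/P^3$. If there is no such search we use the final division, which has $r=0$. Every selection but the outermost is entered straight after a successful search, and an unsuccessful search ends its selection. Thus only $O(\log m)$ searches and $O(\log^2m)$ trials separate consecutive successful searches. Each unit of activity is therefore counted $O(\log^2m)$ times.

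It follows that the budgets of all the probes add up to $m^{1+1/p+o(1)}$. A probe needs $Wm^{1/p+o(1)}$ operations, amortized, as shown in Subsection~\ref{app:probe}. The total is $m^{1+2/p+o(1)}$.

Now put $\alpha=3/p$, and suppose that every problem of volume $m'<m$ needs at most $A(m')^{1+\alpha}$ operations. Since $k^\alpha=27$, the recursive solutions made during the selections need at most
\[
A\sum_j(3k)^j\,O\!\left((\gamma m/k^j)^{1+\alpha}\right)\le AC_1(\gamma m)^{1+\alpha},
\]
where $C_1$ does not depend on $\gamma$. The two final parts need at most $Am^{1+\alpha}(1-\gamma)^\alpha$. Altogether we use at most
\[
m^{1+2/p+o(1)}+Am^{1+\alpha}\left(1-\alpha\gamma+C_1\gamma^{1+\alpha}\right)
\]
operations. We take $\gamma$ so small that $C_1\gamma^\alpha\le\alpha/2$, and then take $A$ large. This gives the bound $O(m^{1+3/p})$ by induction. The proof of Theorem~\ref{thm:main} is completed in the Appendix.

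The factor $m^{o(1)}$ is large, and we do not propose this algorithm for practical use. We have not been able to replace the factor by a power of $\log m$ on every graph. We can do so in the setting of image analysis, with no dynamic data structures beyond those in a planar flow algorithm.

\begin{theorem}
\label{thm:planar}
Suppose that $(\mathcal V,\mathcal E)$ is planar, and that the weights are positive with $\max w_i/\min w_i\le n^C$ for a constant $C$. Then $Q(f)$ can be minimized exactly and deterministically in $O(n\log^5n)$ operations, for all real data and smoothing parameters.
\end{theorem}
This too is proved in the Appendix.

\section{Examples}

\subsection{Image analysis}
With the 4-neighbourhood and equal weights, Theorem~\ref{thm:planar} lowers the bounds $O(n^{5/2})$ and $O(n^2\log n)$ to $O(n\log^5n)$. It also covers a Delaunay triangulation of irregularly spaced points. The 8-neighbourhood, three-dimensional images and missing pixels fall under Theorem~\ref{thm:main}, with the bound $n^{1+o(1)}$.

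\subsection{Isotonic regression}
Weighted least-squares isotonic regression on a directed acyclic graph is the ordered problem with $a_v=w_vy_v$. It can therefore be solved exactly in $m^{1+o(1)}$ operations, for all weights.

\subsection{Parametric minimum cuts}
Suppose we wish to maximize $b_t(S)-\sum_{i\in S,\,j\notin S}\lambda_{i,j}$ over all sets $S$ in a directed graph, for every $t$. This is the parametric minimum cut problem with linear, monotone capacities at the source and the sink. The identity $(f_i-f_j)_+=\max(f_i,f_j)-f_j$ turns it into an ordered problem. Every breakpoint has absolute value at most $\sum|a_v|$ divided by the least positive weight. So Theorem~\ref{thm:main} finds all the breakpoints and a nested family of cuts, for arbitrary real capacities and slopes.

\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section{Appendix: Proofs}

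\subsection{Proofs of Lemmas~\ref{lem:level} and \ref{lem:division}}
The objective (\ref{eq:ordered}) is a constant minus $\int_L^Rb_t(\{f>t\})\,dt$. So the condition in Lemma~\ref{lem:level} is sufficient.

Conversely let $f$ be a minimizer, $t\in[L,R)$ and $T=\{f>t\}$. It is feasible to raise $f$ slightly on $S\setminus T$, or to lower it slightly on $T\setminus S$. Hence the sum of $a_v-w_vf_v$ is nonpositive over the first set and nonnegative over the second. It follows that $b_t(T)-b_t(S)$ is at least the left side of (\ref{eq:sharp}). Thus $T$ is optimal and (\ref{eq:sharp}) holds. The case $t=R$ follows by continuity.

For Lemma~\ref{lem:division}, condition (\ref{eq:division}) gives $b_t(S)\le b_t(U\cup(S\cap H))$. Since optimal sets are closed, the optimal value is $b_t(U)+\beta^+$. This gives the identities in (a). The bounds by $r$ follow on separating the regions of $H$ according to the sign of $b_t$.

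Because the weights are nonnegative, (\ref{eq:division}) also gives
\begin{align*}
b_{t'}(S)-b_{t'}(S\cap U)&\le b_t(S\cap H)&&\mbox{if }t'\ge t,\\
b_{t'}(S)-b_{t'}(S\cup U\cup H)&\le-b_t(H\setminus S)&&\mbox{if }t'\le t.
\end{align*}
The right sides are at most $r$, which proves (b). The left sides are at least $-\delta_{t'}(S)$, which proves (c).

In (d), if $S$ does not contain $Y$ then $b_t(S\cup U\cup Y)\ge b_t(S)+\omega$. The other claims follow from (\ref{eq:division}) and (a).

\subsection{Alterations of the flow}
\label{app:flow}

\subsubsection{Results that we quote}
Consider a graph with $O(m)$ edges that undergoes polynomially many insertions and deletions. Each edge has a positive length and a gradient, which changes sign with the direction of travel. These are fixed-point numbers of $O(\log m)$ bits. A \emph{forest of copies} is a forest whose vertices are labelled by vertices of the graph. Each of its edges either is a copy of an edge of the graph, or joins equal labels and has zero length and gradient. No edge has more than $\kappa$ copies.

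For an explicit $\kappa=m^{o(1)}$ the following can be done deterministically. In (T1) and (T2), initialization takes time $m\kappa$. Each update takes amortized time $\kappa$, which includes listing the changes to the forest.
\begin{enumerate}
\item[(T1)] Maintain a forest of copies and a cycle, given by at most $\kappa$ forest paths and further edges. The ratio of gradient to length along this cycle is at most $1/\kappa$ times the least ratio of any circulation, if that is negative.
\item[(T2)] Maintain a forest of copies and, for each vertex, a list of at most $\kappa$ of its copies. Any two connected vertices have listed copies that are joined by a forest path of length at most $\kappa$ times their distance.
\item[(T3)] Find an integral minimum-cost flow, or a minimum cut, on $j\le m^3$ edges with integer data of $O(\log m)$ bits, in time $j\kappa$.
\end{enumerate}
Here (T1) is the fully dynamic min-ratio cycle structure of Chen et al.\ (2024). For (T2) we run their fully dynamic sparse neighbourhood cover, with its low-diameter trees (Kyng et al.\ 2024), at each of $O(\log m)$ distance scales. As usual, a vertex of large degree is first replaced by a binary tree of very short edges. Statement (T3) is due to van den Brand et al.\ (2023).

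We may assume $\kappa\ge K$, and we put
\[
\epsilon=(3\kappa)^{-p}/100,\qquad\epsilon_0=\epsilon/(16\kappa),\qquad\eta=\epsilon_0/(16\kappa).
\]

\subsubsection{Steps and centring}
We give (T1) and (T2) stored lengths and gradients that are within $\eta\ell_e$ of $\ell_e$ and $h'_e(x_e)$. The stored flow is within $\eta/\ell_e$ of $x_e$. A \emph{step} adds flow along some paths. Its length $\xi\le\eta$ and its gradient $\Gamma$ are the sums, over these paths, of the amount times the stored length or gradient.

Define the \emph{distance} between flows as the sum of $|\log(x_e/x'_e)|$ over the arcs and $|x_e-x'_e|$ over the anchors. A step moves the flow a distance at most $2\xi$, and changes $\Phi$ by at most $2\xi$. By Taylor's theorem it raises $\Phi$ by at most $\Gamma+4\eta\xi$.

Stored values are maintained as in Chen et al.\ (2022, 2024). The amounts added to forest paths are held in dynamic trees (Sleator and Tarjan 1983). A copy reports to its edge when it is deleted, or when the absolute amounts that have crossed it, times its length, reach $\eta/(100p\kappa)$. When the reports reach $\eta/4$, the edge is deleted from (T1) and (T2) and reinserted with fresh values. So steps of total length $\Lambda$ cause $\Lambda m^{o(1)}$ updates, amortized.

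The amounts added by a probe are kept in separate dynamic trees. When it ends, we roll these trees back, replay the changes to the forests without any amounts, and refresh the edges whose stored values changed. This restores the resting flow within the same time bound.

To centre a flow with tolerance $\epsilon'\in\{\epsilon,\epsilon_0\}$, we step along the cycle of (T1) for as long as its ratio is at most $-\epsilon'/(2\kappa)$. Each amount is a power of two, chosen so that $\eta/2\le\xi\le\eta$. If an arc has $\tilde x_e<1/10$ we first use the cycle formed by that arc and two anchors, whose ratio is below $-1/2$. This keeps all arc flows above $1/20$.

Each step lowers $\Phi$ by at least $\epsilon'\xi/(4\kappa)$. At the end no circulation has true ratio below $-\epsilon'$. Shortest-path prices for the costs $\pm h_e'+\epsilon'\ell_e$ then satisfy (\ref{eq:centred}). These prices increase strictly along every arc, so the arcs form no directed cycle.

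\subsubsection{Level sets of the prices}
Let $x$ be $\epsilon$-centred and carry $q$. For an upper set $X$ of the network, $q(X)$ is the flow on the anchors of $X$ minus the flow on the arcs that enter $X$.

Put $X_\zeta=\{z>\zeta\}$. Suppose that $\zeta_0\in\{1/8,3/4\}$ and that $X_{\zeta_0+1/8}$ is not empty. We claim that
\begin{equation}
\label{eq:grow}
q(X_\zeta)\ge\Omega^++8\vol(X_\zeta)\quad\mbox{for some }\zeta\in[\zeta_0,\zeta_0+1/8].
\end{equation}
We use the familiar ball-growing argument. Cut the interval into $K/400$ pieces of width $50/K$. Since $2^{K/400}>m$, on some piece $\vol(X_\zeta)$ varies by a factor of at most two. Every arc $e=(u,v)$ has $x_e(z_v-z_u)\le2$. Averaging over that piece, we find $\zeta$ for which the entering flow is at most $0.08K\vol(X_\zeta)$.

By (\ref{eq:centred}), each anchor of $X_\zeta$ carries at least $0.1K$ plus its term in $\Omega^+$. Every anchor with a positive term belongs to a region of price at least $1-\epsilon$, and so to $X_\zeta$. Since $0.02K\ge8$, the claim follows.

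Taking $q=0$ and $\zeta_0=1/8$, and using symmetry, we see that a centred resting flow satisfies
\begin{equation}
\label{eq:rest}
|z_v|\le1/4\mbox{ at every region},\qquad|x_e|\le0.3K\mbox{ on every anchor}.
\end{equation}

\subsubsection{The resting flow}
New arcs enter with flow $1$ and new anchors with flow $0$. After inserting or removing a set, we restore the balance of each affected region on one of its anchors. When a set $Y$ is split off, the arcs between $Y$ and the rest carry at most $K\vol(Y)$, by (\ref{eq:rest}). When regions merge, we delete the arcs that become loops. The other edges of the region of smaller volume are reattached. This needs $O(m\log m)$ updates in all, and these edges keep their identity and their flow.

While centring the resting flow we contract any arc with $\tilde x_e>3m^3$. Hence every insertion or deletion changes $\Phi$ by $O(K)$ per edge involved, and moves the flow on the other edges a distance $O(K)$ per edge involved. Also $|\Phi|=O(Km)$ at all times, so the anchors carry less than $m^3$ in total absolute value. No arc with a larger flow can enter an upper set of the network. These contractions therefore separate no closed set, and they occur only when the arcs contain a directed cycle. In particular they do not occur after a set is split off.

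Each step lowers $\Phi$ by at least $\epsilon_0\eta/(8\kappa)$. So the total activity is at most $m^{o(1)}$ times the volume ever inserted.

\subsubsection{Raising the supplies}
Put $W'=16W$. Call $d$ \emph{nearly routable} if it lies within $L_1$ distance $W'$ of a vector carried by a nonnegative flow on the arcs alone.

\begin{lemma}
\label{lem:transport}
Let $x$ be $\epsilon$-centred and carry $q$. Let $d$ be a polynomially bounded integer vector with at most $W'$ nonzero entries. There is a procedure that moves through flows carrying $q+\theta d$, $0\le\theta\le1$, and stops only on reaching an $\epsilon$-centred flow that carries $q+d$ or on giving up. After steps of total length $\Lambda\le m^3$ it has used $(\Lambda+W)m^{1/p+o(1)}$ operations, amortized, and has lowered $\Phi$ by at least
\[
\epsilon\Lambda/(4\kappa)-3W'/\epsilon.
\]
It does not give up if $d$ is nearly routable.
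\end{lemma}

To prove this, we first show how to route an integer vector with $j$ nonzero entries, the root absorbing their sum. In the forest of (T2), take the subforest that connects the listed copies of these regions and of the root. Dynamic trees cut it into $O(j\kappa)$ edge-disjoint paths, which we call \emph{segments}. Identify the listed copies of each vertex and apply (T3) to the graph of segments. This gives an integer rate on each segment. The length of this routing is at most $\kappa$ times the least possible.

We maintain a routing $F=F_1+\cdots+F_p$ of $d$. Let $d_i$ be $d$ minus the vector carried by $F_1+\cdots+F_{i-1}$. To \emph{rebuild} level $i$ is to discard $F_i,\ldots,F_p$ and take a new routing of $d_i$ as $F_i$. We begin by building level~1.

A segment is \emph{retired}, that is, dropped from its level, when one of its forest edges is about to change. This adds at most two nonzero entries to each $d_i$. Before using $F$ we look for the least $i\le p$ such that $d_{i+1}$ has at least $(W')^{1-i/p}$ nonzero entries, and rebuild that level. When there is no such $i$ we have $d_{p+1}=0$, so $F$ carries $d$. Such a \emph{scheduled} rebuilding needs $(W')^{1-(i-1)/p}m^{o(1)}$ operations and follows at least $(W')^{1-i/p}/2$ retirements. Since $W=O(Km)$ in every use of the lemma, the cost is $m^{1/p+o(1)}$ for each retirement. (For larger $W$, replace $W'$ by $m$ in this schedule.)

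Let $C_i$ be the stored length of $F_i$, let $C=\sum C_i$, and let $\Gamma$ be the stored gradient of $F$. If $\Gamma\le-\epsilon C$ or $C\le W'/\epsilon$, we add a multiple of $F$ to the flow and centre again. This step has length between $\eta/2$ and $\eta$, unless it brings $\theta$ to $1$. It is recorded lazily: a priority queue passes a segment's pending amount to the dynamic trees when its length reaches $\eta/(100p\kappa)$, or when the segment is dropped. An edge lies on at most $p\kappa$ segments, so the stored values remain accurate.

A step with $\Gamma\le-\epsilon C$ lowers $\Phi$ by at least $\epsilon\xi/2$. The steps with $C\le W'/\epsilon$ have total length at most $W'/\epsilon$. Together with the centring steps, this gives the stated fall in $\Phi$.

It remains to treat the case $\Gamma>-\epsilon C$ and $W'<\epsilon C$. Suppose that $d$ is nearly routable, by an arc flow of true length $B$. Then (\ref{eq:centred}) gives
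\[
-2\epsilon C\le\sum_eh'_e(x_e)F_e\le z^{\top}d+2\epsilon C\le-B/2+2W'+2\epsilon C.
\]
So $B\le12\epsilon C$. Sending the remainder through the anchors, we see that $d$ has a routing of stored length at most $14\epsilon C$.

Whether or not $d$ is nearly routable, some level satisfies
\[
C_i>2\kappa(14\epsilon C+C_1+\cdots+C_{i-1}),
\]
since otherwise $C\le14\epsilon C(3\kappa)^p<C$. We rebuild that level, and give up unless $C_i$ is halved. If $d$ is nearly routable then $d_i$ has a routing no longer than the bracketed sum, so $C_i$ is halved.

Finally, $C_i$ is polynomially bounded, exceeds $1$ whenever this rule is used, and increases only at a scheduled rebuilding of level $i$. So these extra rebuildings multiply the cost by $O(\log m)$. This proves Lemma~\ref{lem:transport}.

\subsection{Proof of Lemma~\ref{lem:probe}}
\label{app:probe}
Suppose $\Omega^+>W$, and apply (\ref{eq:grow}) with $\zeta_0=3/4$. The anchors of $X_\zeta$ carry at least $0.7K$, so $X_\zeta\subseteq X$. Put $\hat b=\lfloor sb\rfloor-1$. Then
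\[
sb(Y)\ge\hat b(Y)\ge\hat b(X_\zeta)\ge q^s(X_\zeta)-2\vol(X_\zeta)>W.
\]
If a closed set $S$ does not contain $Y$, then $\hat b(Y\setminus S)\ge0$ by the choice of $Y$, and so $sb(Y\setminus S)\ge1$. Thus $Y$ has margin $1/s\ge M/P$. When the trial ends, $\rho$ is at most the value $M$ of each of its stages. By Lemma~\ref{lem:division}(d), a verdict caused by exhausting the allowance is therefore true.

For every closed $S$, the flow on the anchors gives
\begin{equation}
\label{eq:spread}
sb(S\cap H)\le3K\vol(S\cap H)+\Omega^+.
\end{equation}
Suppose $\Omega^+\le W$, $sb(H)\ge3W$ and $\delta_t(S)<1/s$. Lemma~\ref{lem:division}(a) gives $sb(S\cap H)>3W-1$. Hence $\vol(S\cap H)\ge W/(3K)$, and the second kind of verdict is true.

At a merging, the net outflows along the arcs differ from $sb$ by at most $3Km+2W\le m^3$ in $L_1$ norm. If $S$ is optimal at any threshold, Lemma~\ref{lem:division}(c) gives $sb(S\cap H)\ge-s|b(H)|\ge-m^3$. So the arcs entering $S\cap H$ carry at most $2m^3$, and none of them is contracted. Every arc that remains carries at most $4m^3$. Therefore $sr\le m^3+4m^4\le m^5$ afterwards. This proves the lemma.

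We also record the cost of a probe. A dynamic convex hull of the points $(w_v,a_v)$ of the regions (Overmars and van Leeuwen 1981) gives the imbalance at any $t$. It also lists the regions in decreasing order of $|b_t(v)|$, in polylogarithmic time each. This provides $d$.

Prices increase along arcs, so every anchor of $X$ carries at least $0.5K$. By (\ref{eq:rest}), $\vol(X)$ is then at most twice the total length of the steps. The set $Y$ is found as a minimum cut, by (T3). With Lemma~\ref{lem:transport}, a probe needs $Wm^{1/p+o(1)}$ operations, amortized.

\subsection{Proof of Lemma~\ref{lem:select}}

\subsubsection{Sizes}
The set $Y$ of step~2 has margin $\rho$ at $R'$, and hence at every smaller threshold. So the working partition remains a division on the whole working window.

Step~2 takes its sets from the record, which is also the latest division. Every later trial within the selection starts from its working division or from that of a selection nested inside it. Thus, whenever a search or a trial begins, both the record and the latest division satisfy $U\supseteq U'$ and $D\supseteq D'$.

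A trial moves volume less than $c$ to each side, and a selection moves less than $2c$. The allowances of nested selections decrease geometrically, and that of the parent is $kc$. Hence $\vol(H'\setminus H)=O(c)$ for both divisions. This proves the claims about volume.

We sort the weights once. The points $\bar t\pm3m\rho_0/w_v$, for all nodes of positive weight, can then be searched without being listed. Only $O(c)$ other points occur in (\ref{eq:candidates}).

\subsubsection{An unsuccessful search}
Let $f$ be a minimizer, and let $\bar f$ be $f$ clipped to $[L',R']$. For $t\in(\bar t,R')$, choose an optimal $S$ with $U'\subseteq S\subseteq U'\cup H'$. By Lemma~\ref{lem:division}(b), applied to the record, $\delta_t(S\cap U)\le m\rho_0$. The upper set $U'\cup\{g>t\}$ is at least as good, so its deficit is at most $m\rho_0$ too. The same holds symmetrically for $t\in(L',\bar t)$. Applying (\ref{eq:sharp}) with $t$ between $g_v$ and $\bar f_v$ gives
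\begin{equation}
\label{eq:estimate}
w_v|g_v-\bar f_v|\le m\rho_0\quad\mbox{for all }v\in H'.
\end{equation}

Let $J$ be the bracket before the bisections and $[\tau,\tau']$ the final bracket. Suppose that $\tau'$ received the verdict `high'; the other case is symmetric. We show that $\tau$ is $c$-high for $H'$.

Let $S$ be closed with $\delta_\tau(S)<\rho/P^2$, and let $S'$ be optimal at $\tau'$. By Lemma~\ref{lem:division}(a) we may suppose that both lie between $U'$ and $U'\cup H'$. Take a node $v\in S\setminus S'$ with $w_v>0$. By (\ref{eq:sharp}),
\[
\tau-\rho_0/w_v\le\bar f_v\le\tau'.
\]
By (\ref{eq:estimate}), the lower of its two points (\ref{eq:candidates}) is below $\tau'$ and the upper is above $\tau$. Neither lies strictly inside $J$, so they enclose $J$, and $w_v|J|\le6m\rho_0$. Therefore
\[
\delta_{\tau'}(S)\le\delta_\tau(S)+(\tau'-\tau)\sum_{v\in S\setminus S'}w_v<\frac{\rho}{P^2}+\frac{6m^2\rho_0}{P^5}<\frac{\rho}{P}.
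\]
The last step uses $\rho>\rho_0/P^3$, which holds because no trial succeeded. The verdict at $\tau'$ now gives $\vol(H'\setminus S)\ge c$.

Thus the point returned by a search is $c$-low unless it equals $L'$, and $c$-high unless it equals $R'$.

\subsubsection{The selection}
Suppose $c\le1$ and the verdict is `low'. Then $\beta^+=\delta_\tau(U_0)\ge\rho/P$. If $\tau\ne R_0$ then $\beta^-=\beta^+-b_\tau(H_0)\ge\rho/P$ as well. Every closed set that contains $H_0$ has deficit at least $\beta^-$, so $\tau$ is also $c$-high. The other verdict is symmetric.

Now suppose $c>1$. At all times $L'$ is $c$-low for $H_0$ or equals $L_0$, and $R'$ is $c$-high or equals $R_0$. This justifies a return in step~4 and, with the result above, a return in step~1. If $\vol(U'\setminus U_0)\ge c$ then $R'$ is $c$-low, by Lemma~\ref{lem:division}(d) applied to each of the sets moved. This justifies a return in step~2.

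To count the passes, suppose that step~4 sets $R'=\tau>L'$. By induction $R'$ is $(c/k)$-low for $H'$. Suppose that the next search starts with record imbalance $\rho_0$ and is successful, so that $\rho\le\rho_0/P^3$. Choose $S\supseteq U'$ optimal at $R'$. Then $\delta_{R'}(S\cap U)\le m\rho$ by Lemma~\ref{lem:division}(b). By the choice of $Y$,
\[
\delta_{R'}(U'\cup Y)\le2m\rho<\rho_0/P^2.
\]
Hence $\vol(Y)\ge c/k$. So every execution of step~2 after the first adds at least $c/k$ to one side, and there are at most $2k+1$ passes.

\subsection{Proof of Lemma~\ref{lem:later}}
We treat case (b) first. Let $(U_1,H_1,D_1)$ be the later division. Consider a probe with budget $W$, made from the division $(U,H,D)$. Throughout it we have $sr_1\le1$.

\subsubsection{The supplies are nearly routable}
Suppose that the probe holds a value $s$ with $\Omega^\pm\le W$. If $t_1\le t$, let $S$ be optimal at $t$. By Lemma~\ref{lem:division}(b), $\delta_t(S\cap U_1)\le r_1$. The anchors of $U_1\cap H$ are later deleted, so this set has volume at most $\mu$. Lemma~\ref{lem:division}(a) and (\ref{eq:spread}) give
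\[
s\beta^+\le3K\mu+W+1\le2W.
\]
If $t_1\ge t$ the same bound holds for $s\beta^-$. When $t_1=t$ both hold, so $s|b(H)|<3W$. When $W\ge3Kc$, the event $s|b(H)|\ge3W$ ends the trial. Whenever the probe goes on to raise the supplies, we therefore have
\begin{equation}
\label{eq:seven}
s(\beta^++\beta^-)\le7W.
\end{equation}

At most $2\mu$ regions of $H$ fail to be regions of $H_1$. For the others we use
\[
|b_t(v)|\le|b_{t_1}(v)|+w_v|t_1-f_v|+w_v|f_v-t|,
\]
where $f$ is a minimizer. Applying (\ref{eq:sharp}) to $U$ and $U\cup H$ shows that the last terms add up to at most $\beta^++\beta^-$. In the same way the middle terms add up to at most $r_1$. Hence
\[
\nu:=\sum_{v}\min(1,s|b(v)|)\le2\mu+2+7W\le8W.
\]
So $d$ has at most $2\nu\le16W$ nonzero entries, and $\|d-sb\|_1\le\nu$. By the max-flow min-cut theorem, $b$ is within $L_1$ distance $\beta^++\beta^-$ of a vector carried by a nonnegative arc flow. Thus $d$ is nearly routable.

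\subsubsection{The probe is short}
Let $x^0$ be the resting flow from which the probe starts. Let $x$ be its flow after steps of total length $\Lambda$, carrying $q=q^s+\theta d$. Let $x^1$ be the later resting flow, with prices $z$. We extend $z$ by $1$ on $U_1$ and by $-1$ on $D_1$.

By (\ref{eq:rest}), each set $\{z>\zeta\}$ with $-1<\zeta<1$ is closed and lies between $U_1$ and $U_1\cup H_1$. Its deficit at $t_1$ is at most $r_1$. Integrating Lemma~\ref{lem:division}(c) over $\zeta$ gives
\[
\sum_{v\in H}z_vb(v)=\int_{-1}^1b(H\cap\{z>\zeta\})\,d\zeta-b(H)\ge-|b(H)|-2r_1.
\]
Since $\|q-(1+\theta)sb\|_1\le2\nu$ and $s|b(H)|<3W$, we obtain $z^\top q\ge-24W$.

For $e=(u,v)$ put $\chi_e(y)=h_e(y)-(z_u-z_v)y$. Summing over the respective networks,
\[
\Phi(x)=\sum_e\chi_e(x_e)+z^\top q,\qquad\Phi(x^1)=\sum_e\chi_e(x^1_e).
\]
Consider an edge that stays in the network between the two times. On an anchor, convexity and (\ref{eq:centred}) give $\chi_e(x_e)-\chi_e(x_e^1)\ge-\epsilon_0|x_e-x_e^1|$. On an arc, put $y=x_e/x_e^1$ and $\omega=(z_v-z_u)x_e^1$, so that $|\omega-1|\le\epsilon_0$. The difference is then
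\[
-\log y+\omega(y-1)\ge(\omega-1)\log y\ge-\epsilon_0|\log y|.
\]
The distance between $x$ and $x^1$ on these edges is at most $2\Lambda+O(K\mu)$.

There are at most $\mu$ other edges. On those of the earlier network $\chi_e(x_e)\ge-O(K)$, because $z$ does not decrease along arcs, $|z|\le1$ and $x_e$ is polynomially bounded. (The arcs are acyclic, so no arc carries more than $\|q\|_1$ plus the total absolute flow on the anchors.) On those of the later network $\chi_e(x_e^1)\le O(K)$, by (\ref{eq:centred}) and (\ref{eq:rest}). Finally, $\Phi(x^0)-\Phi(x^1)=O(K\mu)$. Together these bounds give
\[
\Phi(x^0)-\Phi(x)\le2\epsilon_0\Lambda+O(W).
\]

On the other hand, Lemma~\ref{lem:transport}, summed over the $O(K)$ values of $s$, gives
\[
\Phi(x^0)-\Phi(x)\ge\epsilon\Lambda/(4\kappa)-O(KW/\epsilon).
\]
As $2\epsilon_0=\epsilon/(8\kappa)$, we have $\Lambda=O(\kappa KW/\epsilon^2)<W/\epsilon^4$. So the probe does not give up.

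\subsubsection{Few sets are split off}
There is no overflow at the first value of $s$, by (\ref{eq:rest}). If a set is split off at $s$, then (\ref{eq:seven}) held at $s/2$, so $s(\beta^++\beta^-)\le14W$. By Lemmas~\ref{lem:probe} and \ref{lem:division}(d), the move multiplies $\beta^++\beta^-$ by at most $13/14$. This sum is at most $mM$ when the stage begins, and is at least $M/P$ whenever a set is split off. So fewer than $K$ sets are split off at budget $W$, and the stage ends at that budget.

In case (a) no later division is needed. Inequality (\ref{eq:spread}) gives $s\beta^\pm\le2W$ directly. Also $\nu\le m\le W$, and $\Phi(x^0)-\Phi(x)=O(Km)=O(W)$. The rest of the argument is unchanged.

\subsection{Proof of Theorem~\ref{thm:main}}
For each $p\ge4$, Section~\ref{sec:complexity} gives a correct algorithm that uses at most $A_pm^{1+3/p}$ operations. We run the algorithms for $p=4,\ldots,4+\lceil\log_2m\rceil$ side by side and stop when one finishes. For every fixed $p$ this needs $O(m^{1+3/p}\log m)$ operations, so it needs $m^{1+o(1)}$.

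It remains to bound the lengths of the numbers on rational input. The flows are dyadic numbers of polylogarithmic length. The factor $s$, and the products formed by the convex hull, are used only in comparisons and rounding. Every other number is obtained from earlier ones by an addition or subtraction, or by multiplying or dividing by a short integer or a sum of input weights. Each such operation adds polynomially many bits to a common denominator and to the largest numerator. So all numbers have polynomial length.

\subsection{Proof of Theorem~\ref{thm:planar}}
We scale $Q$ so that $\min w_i=1$, and write $w_*=\sum w_i$. The ordered problem is planar and has a unique minimizer $f$. We widen its window so that the bounds are not attained.

A \emph{part} consists of the nodes whose values lie in some interval, with some arcs contracted whose ends have equal values. The restriction of $f$ is the unique solution of the ordered problem on a part. We call a region \emph{weighted} if it contains a vertex of $\mathcal V$.

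We tidy a part as follows. An unweighted region that receives arcs from only one region is merged with it. Unweighted regions that receive arcs from the same two regions are combined, and parallel arcs are dropped. If there are $n'$ weighted regions then, by planarity, at most $4n'$ regions and $O(n')$ arcs remain.

Borradaile et al.\ (2011) find a maximum flow with many sources and sinks in a planar network of size $n'$ in $O(n'\log^3n')$ operations. We attach a source or sink of capacity $|b_t(v)|$ to each region. One such computation writes $b_t$ as the net outflow of a nonnegative arc flow $x$ plus a remainder $u$, where $\sum(u_v)_+$ is the optimal value. It also gives the least and greatest optimal sets, which are $\{f>t\}$ and $\{f\ge t\}$. So it compares $t$ with the lower median $t^*$ of $f$ over the weighted regions. If a comparison ever gives equality, we divide the part at $t^*$, and the middle piece is solved.

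Otherwise we search among the ratios $a_v/w_v$ of the weighted regions, and the midpoints of consecutive ratios. This finds the ratio $t_0$ nearest to $t^*$. Put $\sigma=|t^*-t_0|>0$, and suppose by symmetry that $t^*>t_0$. With $x$ and $u$ computed at $t_0$, every upper set satisfies
\[
\delta_{t_0}(S)=\sum_{v\notin S}(u_v)_++\sum_{v\in S}(-u_v)_++\sum_{e\ \mathrm{entering}\ S}x_e.
\]
Each set $\{f=t\}$ has $b_t=0$. So for $S=\{f>t^*\}$ this deficit is the sum of $w_v(f_v-t_0)$ over $t_0<f_v\le t^*$, which lies between $\sigma$ and $w_*\sigma$. Hence one of the numbers $\xi=x_e$ or $\xi=|u_v|$ satisfies
\[
\xi/w_*\le\sigma\le m\xi.
\]
We make a binary search among all the points $t_0+\xi/w_*$ and $t_0+m\xi$. This brackets $t^*$ within length $mw_*\sigma$. After $O(\log n)$ bisections we have $\tau<t^*<\tau'$ with $\theta:=\tau'-\tau\le\sigma/(10mw_*)$.

We divide the part into $\{f\le\tau\}$, $\{\tau<f\le\tau'\}$ and $\{f>\tau'\}$. Each outer piece lacks at least $n'/2$ of the weighted regions. On the middle piece we compute a flow at $\tau$. The whole piece is optimal there, so $u\ge0$ and $\sum u_v\le w_*\theta$. Every set $\{f>t\}$ in this piece has $b_\tau\ge0$, so it is entered by a flow of at most $w_*\theta$. We may therefore contract all arcs that carry more than $w_*\theta$.

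Every weighted region has $|b_\tau(v)|\ge\sigma-\theta\ge9mw_*\theta$, so each one in the middle piece meets such an arc. Thus the middle piece also has at least $n'/2$ fewer regions than the part.

Each piece consequently has at most $7/8$ as many regions as its part, and the recursion has depth $O(\log n)$. At each depth the parts have total size $O(n)$, and each needs $O(\log n)$ flow computations. The total is $O(n\log^5n)$.

\section*{References}
\begin{description}
\item Borradaile, G., Klein, P. N., Mozes, S., Nussbaum, Y., and Wulff-Nilsen, C. (2011), ``Multiple-Source Multiple-Sink Maximum Flow in Directed Planar Graphs in Near-Linear Time,'' in \emph{Proceedings of FOCS 2011}, arXiv:1105.2228.
\item Chambolle, A., and Darbon, J. (2009), ``On Total Variation Minimization and Surface Evolution Using Parametric Maximum Flows,'' \emph{International Journal of Computer Vision}, \textbf{84}, 288--307.
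\item Chen, L., Kyng, R., Liu, Y. P., Meierhans, S., and Probst Gutenberg, M. (2024), ``Almost-Linear Time Algorithms for Incremental Graphs: Cycle Detection, SCCs, $s$-$t$ Shortest Path, and Minimum-Cost Flow,'' in \emph{Proceedings of STOC 2024}, arXiv:2311.18295.
\item Chen, L., Kyng, R., Liu, Y. P., Peng, R., Probst Gutenberg, M., and Sachdeva, S. (2022), ``Maximum Flow and Minimum-Cost Flow in Almost-Linear Time,'' in \emph{Proceedings of FOCS 2022}, arXiv:2203.00671.
\item Dadush, D., Orlin, J. B., Sidford, A., and V\'egh, L. A. (2025), ``From Incremental Transitive Cover to Strongly Polynomial Maximum Flow,'' arXiv:2510.20368.
\item Davies, P. L., and Kovac, A. (2001), ``Local Extremes, Runs, Strings and Multiresolution,'' \emph{The Annals of Statistics}, \textbf{29}, 1--65.
\item Gallo, G., Grigoriadis, M. D., and Tarjan, R. E. (1989), ``A Fast Parametric Maximum Flow Algorithm and Applications,'' \emph{SIAM Journal on Computing}, \textbf{18}, 30--55.
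\item Hochbaum, D. S. (2001), ``An Efficient Algorithm for Image Segmentation, Markov Random Fields and Related Problems,'' \emph{Journal of the ACM}, \textbf{48}, 686--701.
\item Kolmogorov, V., Pock, T., and Rol\'inek, M. (2016), ``Total Variation on a Tree,'' \emph{SIAM Journal on Imaging Sciences}, \textbf{9}, 605--636.
\item Kovac, A., and Smith, A. D. A. C. (2009), ``Regression on a Graph,'' arXiv:0911.1928.
\item Kyng, R., Meierhans, S., and Probst Gutenberg, M. (2024), ``A Dynamic Shortest Paths Toolbox: Low-Congestion Vertex Sparsifiers and Their Applications,'' in \emph{Proceedings of STOC 2024}, arXiv:2311.06402.
\item Megiddo, N. (1983), ``Applying Parallel Computation Algorithms in the Design of Serial Algorithms,'' \emph{Journal of the ACM}, \textbf{30}, 852--865.
\item Orecchia, L., and Zhu, Z. A. (2014), ``Flow-Based Algorithms for Local Graph Clustering,'' in \emph{Proceedings of SODA 2014}, pp.\ 1267--1286.
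\item Orlin, J. B. (1993), ``A Faster Strongly Polynomial Minimum Cost Flow Algorithm,'' \emph{Operations Research}, \textbf{41}, 338--350.
\item Orlin, J. B. (2013), ``Max Flows in $O(nm)$ Time, or Better,'' in \emph{Proceedings of STOC 2013}, pp.\ 765--774.
\item Overmars, M. H., and van Leeuwen, J. (1981), ``Maintenance of Configurations in the Plane,'' \emph{Journal of Computer and System Sciences}, \textbf{23}, 166--204.
\item Sleator, D. D., and Tarjan, R. E. (1983), ``A Data Structure for Dynamic Trees,'' \emph{Journal of Computer and System Sciences}, \textbf{26}, 362--391.
\item Tardos, \'E. (1985), ``A Strongly Polynomial Minimum Cost Circulation Algorithm,'' \emph{Combinatorica}, \textbf{5}, 247--255.
\item van den Brand, J., Chen, L., Kyng, R., Liu, Y. P., Peng, R., Probst Gutenberg, M., Sachdeva, S., and Sidford, A. (2023), ``A Deterministic Almost-Linear Time Algorithm for Minimum-Cost Flow,'' in \emph{Proceedings of FOCS 2023}, arXiv:2309.16629.
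\end{description}

\end{document}
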